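\documentclass[preprint,12pt]{elsarticle}

\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\str}[1]{\mathbf{#1}}
\newcommand{\Prof}{\mathcal{P}}
\DeclareMathOperator{\Age}{Age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sep}{Sep}

\begin{document}

\begin{frontmatter}

\title{Ramsey without classification \\ \Large Precompact expansions of binary structures without imaginaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely bounded homogeneous structure in a binary language with no algebraicity and weak elimination of imaginaries has a precompact Ramsey expansion. For these structures this answers the precompact form of a question of Bodirsky, Hubi\v cka and Kone\v cn\'y, who showed that the Ramsey expansion conjecture fails in arity four. The proof uses neither a classification nor a procedure for completing amalgams. As a consequence, the ages of these structures satisfy K\H{o}nig's lemma up to a bounded ambiguity.
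\end{abstract}

\end{frontmatter}

\section{Introduction}

If a diagram of finite nonempty sets admits no compatible selection of one element from each set, can one at least select boundedly many? The shapes for which a single element always suffices were determined by Hadek.

\begin{thm}[Hadek \cite{hadek}]
\label{thm:hadek}
An essentially small, locally finite category $\cat C$ is confluent and Ramsey if and only if every functor from $\cat C^{op}$ to finite nonempty sets has a nonempty limit.
\end{thm}

Few classes of finite structures are Ramsey, but many become Ramsey after a \emph{precompact} expansion, one which decorates each structure in only finitely many ways. Such an expansion yields bounded selections. If there is one, then there is a unique minimal one \cite{KPT,NVT,hadek}, so the main problem is existence.

Bodirsky, Pinsker and Tsankov \cite{BPT} asked whether every homogeneous structure in a finite relational language has a Ramsey expansion of the same kind. This became known as the Ramsey expansion conjecture. Among $\omega$-categorical structures, even precompact Ramsey expansions need not exist \cite{EHN,BHJN}. Bodirsky, Hubi\v cka and Kone\v cn\'y \cite{BHK} recently refuted the conjecture itself, by a finitely bounded strong amalgamation class of arity four. They ask whether it holds in \emph{binary} languages, those of arity at most two, or whether one can at least find a precompact Ramsey expansion there \cite[Question~1]{BHK}.

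The evidence for a positive answer comes from classes whose amalgams are understood explicitly. These include free amalgamation classes \cite{NR77}, classes with a suitable completion procedure \cite{HN}, and the catalogues of homogeneous digraphs \cite{JLNW} and metrically homogeneous graphs \cite{metric}; see the survey \cite{HK}. No classification of binary homogeneous structures is available. Our main theorem does without one.

\begin{thm}
\label{thm:main}
Let $\str M$ be a finitely bounded homogeneous structure in a finite binary language. If $\str M$ has no algebraicity and weak elimination of imaginaries, then its age has finite Ramsey degrees, and $\str M$ has a precompact homogeneous Ramsey expansion.
\end{thm}

We use the last two hypotheses only in the following form: after fixing finitely many points, all remaining orbits are infinite and primitive. The order of the rationals, the Henson graphs, the generic partial order and the dense local order are examples. The theorem does not settle the binary question in full. We do not remove its hypotheses, and we do not show that the expansion can be taken in a finite language. For the structures it covers, it answers the opening question.

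\begin{thm}
\label{thm:konig}
For $\str M$ as above there are numbers $d_A$, $A\in\Age(\str M)$, such that every diagram $\cat D$ of finite nonempty sets in the shape of $\Age(\str M)^{op}$ has a subdiagram $\cat D'$ with $1\le|\cat D'_A|\le d_A$ for all $A$.
\end{thm}

The proof of Theorem~\ref{thm:main} is an induction on the class of finite structures which fit into the orbits of a tuple. Fixing parameters can only shrink this class. In Section~\ref{sec:criteria} we bound the Ramsey degree of a tuple in three situations: when no parameters shrink its class, when parameters from an indiscernible sequence do, and when all parameters from an interval of a linear order do. In Section~\ref{sec:proof} we show that a minimal counterexample cannot avoid these situations. Section~\ref{sec:consequences} contains the consequences.

Several tools have predecessors. Ages of orbits were used for vertex colourings by Sauer \cite{Sauer}, and their many-sorted version for free amalgamation classes by Zucker \cite{ZuckerBig}. Proposition~\ref{prop:partite} adapts the partite lemma of Ne\v set\v ril and R\"odl \cite{NR89}. Types are treated as parameter words as in \cite{Hubicka}. The use of Ramsey's theorem in Proposition~\ref{prop:sort} recalls Lachlan's argument \cite{Lachlan}, and the search for a definable linear order is inspired by Simon's work on NIP structures \cite{Simon}.

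\section{Preliminaries}
\label{sec:prelim}

\subsection{Structures and Orbits}

See \cite{Macpherson} for Fra\"iss\'e theory. All structures are countable. Until Section~\ref{sec:consequences}, all languages are finite, relational and binary. A structure is \emph{$k$-bounded} if a finite structure belongs to its age as soon as all substructures with at most $k$ points do. Being finitely bounded means being $k$-bounded for some $k$, and we fix $k\ge3$.

Tuples have pairwise distinct entries and are also treated as sets. Juxtaposition denotes concatenation or union, and $Z$ always denotes a finite set. For a homogeneous structure $\str M$, let $G_Z$ be the pointwise stabilizer of $Z$ in $\Aut(\str M)$, and let $[a/Z]$ be the $G_Z$-orbit of a point $a$. Tuples in the same $G_Z$-orbit are \emph{conjugate over $Z$}, written $x\equiv_Zx'$. Conjugates over $\emptyset$ are called \emph{copies}. Since the language is binary,
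\begin{equation}
\label{eq:binary}
\begin{gathered}
x\equiv_Zx'\iff x'\text{ is a copy of }x\text{ and }x_i'\in[x_i/Z]\text{ for all }i,\\
[a/ZZ']=[a/Z]\cap[a/Z'].
\end{gathered}
\end{equation}
Hence any union of $G_Z$-orbits, with the orbits named, is again homogeneous, and $G_Z$ induces a dense subgroup of its automorphism group. In particular, whether $G_Z$ is primitive on an orbit depends only on the age of that orbit.

The structure $\str M$ has \emph{no algebraicity} if $[a/Z]$ is infinite whenever $a\notin Z$. This is equivalent to strong amalgamation of the age. A tuple outside $Z$ then has conjugates over $Z$ which avoid any given finite set. We often use this tacitly to make choices disjoint.

\begin{defin}
A structure is \emph{admissible} if it is homogeneous, $k$-bounded, has no algebraicity, and $G_Z$ is primitive on $[a/Z]$ for all $Z$ and all $a\notin Z$.
\end{defin}

\begin{lem}
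\label{lem:wei}
A $k$-bounded structure as in Theorem~\ref{thm:main} is admissible.
\end{lem}

\begin{proof}
Let $G_{Za}\le H\le G_Z$. By weak elimination of imaginaries, the open subgroup $H$ lies between the pointwise and the setwise stabilizer of some finite set $A$. As there is no algebraicity, $G_A\le G_Z$ gives $Z\subseteq A$, and the $G_{Za}$-invariance of $A$ gives $A\subseteq Za$. So $H=G_Z$ or $H=G_{Za}$, which is primitivity.
\end{proof}

\subsection{Profiles}

For the rest of this section, $\str M$ is homogeneous, $k$-bounded and has no algebraicity.

\begin{defin}
Let $x=(x_1,\dots,x_m)$ be a tuple outside $Z$. Its \emph{profile} $\Prof(x/Z)$ consists of the finite structures, with points labelled by $1,\dots,m$, which have an embedding into $\str M$ sending each point with label $i$ into $[x_i/Z]$. We call $x$ \emph{big over $Z$} if $\Prof(x/Z)=\Prof(x/\emptyset)$, and \emph{small over $Z$} otherwise. Both terms imply that $x$ avoids $Z$.
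\end{defin}

\begin{exam}
In the generic triangle-free graph, a vertex is small over each of its neighbours. In $(\mathbb Q,<)$ single points are never small, and a pair is small exactly over the points between its entries.
\end{exam}

\begin{lem}
\label{lem:profiles}
\leavevmode
\begin{enumerate}
\item $\Prof(x/Z)$ is the age of a $k$-bounded homogeneous structure $\str M(x/Z)$ with no algebraicity, whose orbits are the $m$ label classes. It is admissible if $\str M$ is. For given $m$ and a given language, there are only finitely many possible profiles.
\item If $x$ is big over $Z$, then so is every tuple in $\bigcup_i[x_i/Z]$.
\item If $xy$ is big over $Z$, then $\Prof(x/Zy)=\Prof(x/y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The labels of a structure $B$ prescribe all relations between $B$ and $Z$, and $B\in\Prof(x/Z)$ if and only if the resulting structure on $BZ$ lies in $\Age(\str M)$. This gives $k$-boundedness and strong amalgamation, and there are only finitely many $k$-bounded classes. A finite subset $Z'$ of $\str M(x/Z)$ can be placed in $\str M$ according to its labels. Profiles over $Z'$ in $\str M(x/Z)$ are then profiles over $ZZ'$ in $\str M$. In particular the orbits have the same ages, so primitivity is inherited.

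The second item follows by relabelling. For the third, let $B\in\Prof(x/y)$. Together with $y$ it forms a member of $\Prof(xy/\emptyset)=\Prof(xy/Z)$. Embed this member accordingly, and move the image of $y$ back to $y$ by an element of $G_Z$. By \eqref{eq:binary}, this shows $B\in\Prof(x/Zy)$.
\end{proof}

\subsection{Ramsey Degrees}

A \emph{colouring} is a map from the $m$-tuples of $\str M$ to a finite set. We call $\chi'$ a \emph{$Z$-limit} of $\chi$ if on every finite set it agrees with $\chi\circ g$ for some $g\in G_Z$. A colouring is \emph{$Z$-minimal} if it is a $Z$-limit of each of its $Z$-limits. By compactness, every colouring has a $Z$-minimal $Z$-limit. We omit $Z$ when it is empty.

\begin{defin}
The \emph{degree} $\deg(x)$ is the least $d\le\infty$ such that every colouring has a limit with at most $d$ values on the copies of $x$. We write $\deg(x/Z)$ for the degree in $\str M(x/Z)$ of the tuple $x$, where $x_i$ has label $i$.
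\end{defin}

By compactness, $\deg(x)\le d$ if and only if, for every colouring, every finite set of copies of $x$ has an image under an automorphism on which at most $d$ colours occur. So this is the usual Ramsey degree for embeddings.

\begin{lem}
\label{lem:minimal}
Let $\chi$ be $Z$-minimal, and let the entries of $x$ lie in distinct $G_Z$-orbits outside $Z$. Then $\chi$ takes at most $\deg(x/Z)$ values on the conjugates of $x$ over $Z$.
\end{lem}

\begin{proof}
The union of these orbits is $\str M(x/Z)$, and $G_Z$ is dense in its automorphism group. So some $Z$-limit $\chi'$ of $\chi$ has the required property, and $\chi$ is a $Z$-limit of $\chi'$.
\end{proof}

We need two classical results. The Hales--Jewett theorem \cite{HJ} says that for a finite alphabet $\Sigma$ and large $n$, every $r$-colouring of $\Sigma^n$ has a monochromatic combinatorial line. Write $[n]=\{1,\dots,n\}$, and call a surjection $[n]\to[s]$ \emph{rigid} if the values first occur in increasing order. The Graham--Rothschild theorem \cite{GR} says that for $t\le s$ and large $n$, every $r$-colouring of the rigid surjections $[n]\to[t]$ is constant on $\{\sigma\circ\rho\mid\sigma:[s]\to[t]\text{ rigid}\}$ for some rigid $\rho:[n]\to[s]$.

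\begin{lem}
\label{lem:GR}
For every finite set $\Sigma$ there is a number $\kappa(\Sigma)$ with the following property. For all $s$ and $r$ there is $n$ such that every $r$-colouring $F$ of $\Sigma^n$ takes at most $\kappa(\Sigma)$ values on $\{h\circ\rho\mid h:[s]\to\Sigma\}$, for some surjection $\rho:[n]\to[s]$.
\end{lem}

\begin{proof}
Each $h$ factors as $\iota\circ\sigma$ with $\sigma:[s]\to[t]$ rigid and $\iota:[t]\to\Sigma$ injective. Colour a rigid $\tau:[n]\to[t]$ by the function $\iota\mapsto F(\iota\circ\tau)$, and apply the Graham--Rothschild theorem successively for all $t\le\min(s,|\Sigma|)$. Then $F(h\circ\rho)$ depends only on $\iota$.
\end{proof}

\section{Criteria for Finite Degree}
\label{sec:criteria}

In this section $\str M$ is again homogeneous, $k$-bounded and has no algebraicity. A tuple is \emph{transversal} if its entries lie in distinct $\Aut(\str M)$-orbits.

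\subsection{Tuples which are never small}

\begin{prop}
\label{prop:partite}
If a transversal tuple $x$ is not small over any finite set, then $\deg(x)=1$.
\end{prop}

\begin{proof}
We may assume $\str M=\str M(x/\emptyset)$, and we call the orbit of $x_i$ the $i$-th sort. Say that a pair of points of sorts $i$ and $j$ is \emph{internal} if it has the isomorphism type of $(x_i,x_j)$. For $i=j$ this means that the two points are equal. The age is closed under the following operations.
\begin{enumerate}
\item Replace a point by any member of the age consisting of points of the same sort. The new points inherit its relations to the other points.
\item Change the type of an internal pair of distinct points to any type which occurs between the two sorts.
\end{enumerate}
Indeed, the point or pair extends to a copy of $x$ avoiding the other points, so it is big over them.

For $A$ and $B$ in the age, with sorts $A_i$ and $B_i$, define $A*B$ on $\bigcup_iA_i\times B_i$ as follows. The pair $((a,b),(a',b'))$ has the type of $(b,b')$ if $(a,a')$ is internal, and the type of $(a,a')$ otherwise. It arises from $A$ by the two operations, so it lies in the age. Put $B^1=B$ and $B^{n+1}=B^n*B$. The points of $B^n$ are words. A pair of words has the type found at its first non-internal position, and is internal if there is no such position.

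Let $B$ be a finite substructure and let $\Sigma\ne\emptyset$ be the set of copies of $x$ in $B$. Each word in $\Sigma^n$ determines a copy of $x$ in $B^n$. For large $n$, any colouring with a given number of colours has a monochromatic line in $\Sigma^n$. Send $b\in B_i$ to the word which has $b$ at the variable positions, and the $i$-th entry of the fixed letter at each other position. Fixed positions are always internal, so this is an embedding $B\to B^n$. It maps $\Sigma$ onto the line.
\end{proof}

\subsection{Covers}

\begin{defin}
A transversal tuple $x$ is \emph{critical} if $\deg(x)=\infty$, but $\deg(x/Z)<\infty$ whenever $x$ is small over $Z$. A set $Z$ \emph{covers} $x$ if for every finite set of copies of $x$, some automorphism makes all of them small over $Z$.
\end{defin}

There are finitely many profiles. So for critical $x$ there is one number $d$ with $\deg(x'/Z)\le d$ whenever a copy $x'$ is small over $Z$. We keep this notation.

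\begin{lem}
\label{lem:cover}
No finite set covers a critical tuple.
\end{lem}

\begin{proof}
The copies of $x$ form finitely many $G_Z$-orbits, say $\tau$. By Lemma~\ref{lem:minimal}, a $Z$-minimal colouring takes at most $\tau d$ values on the copies which are small over $Z$. If $Z$ covered $x$, we would get $\deg(x)\le\tau d$.
\end{proof}

A sequence of distinct points outside $Z$ is \emph{indiscernible over $Z$} if any two subsequences of equal length are conjugate over $Z$.

\begin{lem}
\label{lem:sequence}
Let $x$ be critical. Then no $Z$ has the following property. For every list $x^1,\dots,x^l$ of copies of $x$, repetitions allowed, there are an automorphism $g$ and a sequence $w_1,\dots,w_l$, indiscernible over $Z$ and avoiding all $gx^j$, such that each $gx^i$ is small over $Zw_i$.
\end{lem}

\begin{proof}
Suppose that $Z$ has this property. Let $\tau$ be the number of $G_Z$-orbits of copies of $x$, and let $\Sigma$ be the set of isomorphism types of $(m+1)$-tuples. We show $\deg(x)\le\kappa(\Sigma)\tau d$. Take a colouring $\chi$ with $r$ colours and copies $x^1,\dots,x^s$ of $x$. Let $n$ be given by Lemma~\ref{lem:GR} for $s$ and $2^{r\tau}$ colours.

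Apply the property to the list $x^1,\dots,x^s$ repeated very many times, and rename $gx^i$ as $x^i$. The sequence splits into blocks of length $s$. By the pigeonhole principle there are $n$ blocks such that the type of $x^i$ together with the $j$-th point of the block is the same letter $h_i(j)\in\Sigma$ for all of these blocks.

Let $w$ be any subsequence of length $n$, and replace $\chi$ by a $Zw$-minimal limit. A copy of $x$ outside $Zw$ has a word in $\Sigma^n$ which lists its types with the entries of $w$. By \eqref{eq:binary}, this word and its $G_Z$-orbit determine its $G_{Zw}$-orbit. Let $F(u)$ record, for each $G_Z$-orbit, the set of colours of the copies in that orbit with word $u$. Take $\rho$ from Lemma~\ref{lem:GR}.

For each $p\in[n]$, choose the $\rho(p)$-th point of the $p$-th block. Some $f\in G_Z$ sends these points to $w$. Then $fx^i$ has the word $h_i\circ\rho$, and it is small over $Zw$ because $\rho$ is onto. By Lemma~\ref{lem:minimal}, the tuples $fx^i$ have at most $\kappa(\Sigma)\tau d$ colours.
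\end{proof}

The next lemma produces such sequences.

\begin{lem}
\label{lem:free}
Let $y$ be a transversal tuple which is not small over any finite subset of $\bigcup_i[y_i/\emptyset]$. Let $y$ be big over $Z_0$, and let $a\notin Z_0y$. For every list $y^1,\dots,y^l$ of copies of $y$ there are an automorphism $g$ and a sequence $a_1,\dots,a_l$, indiscernible over $Z_0$ and avoiding all $gy^j$, with $(gy^i)a_i\equiv_{Z_0}ya$ for all $i$.
\end{lem}

\begin{proof}
By Ramsey's theorem, choose $n$ such that every $n$-tuple in $[a/Z_0]$ has a subsequence of length $l$ which is indiscernible over $Z_0$. Consider pairs $(Z,w)$ where $Z\supseteq Z_0$, the tuple $y$ is big over $Z$, and $w$ is an $n$-tuple in $[a/Z_0y]$ outside $Z$. Choose one with $\Prof(w/Z)$ minimal under inclusion. Put $O=\bigcup_i[y_i/Z]$. We claim that
\begin{equation}
\label{eq:free}
\Prof(w'/ZF)=\Prof(w/Z)
\end{equation}
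for every tuple $w'$ with $w'_j\in[w_j/Z]$ for all $j$, and every finite $F\subseteq O$ avoiding $w'$.

First assume that there is $y'$ with $y'w'_j\equiv_Zyw_j$ for all $j$. Moving $y'$ over $Zw'$, we make it avoid $F$. By Lemma~\ref{lem:profiles}, the tuple $y'F$ is big over $Z$, and
$$\Prof(y'/ZF)=\Prof(y'/F)=\Prof(y'/\emptyset).$$
Therefore an element of $G_Z$ sending $y'$ to $y$ turns $(ZF,w')$ into one of the pairs under consideration, and \eqref{eq:free} follows from minimality. In particular $\Prof(w/Zy)=\Prof(w/Z)$. Every $w'$ as in the claim is itself a member of this profile, so it is conjugate over $Z$ to a tuple with $j$-th entry in $[w_j/Zy]$. Hence $y'$ always exists, and the claim is proved.

Let $w_{j_1},\dots,w_{j_l}$ be indiscernible over $Z_0$. Since $y$ is transversal and big over $Z$, an automorphism $g$ moves $\bigcup_iy^i$ onto a set $F\subseteq O$, and then $gy^i\equiv_Zy$. Choose $w'$ as in the claim with $(gy^i)w'_{j_i}\equiv_Zyw_{j_i}$ for all $i$. By \eqref{eq:free}, there is a copy $w''$ of $w$ with $w''_j\in[w'_j/ZF]$ for all $j$. Then $w''\equiv_Zw$, and we take $a_i=w''_{j_i}$.
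\end{proof}

\subsection{Linear orders}

\begin{prop}
\label{prop:order}
Let $\str M$ be admissible, and let $x$ be critical and big over $Z$. Let $T$ be a $G_Z$-orbit outside $Z$, different from all $[x_i/Z]$, with a $G_Z$-invariant linear order. Then every nonempty open interval of $T$ contains a point $t$ such that $x$ is big over $Zt$.
\end{prop}

\begin{proof}
The order has no endpoints by transitivity, and it is dense since there is no algebraicity. Put $P=\bigcup_i[x_i/Z]$. For finite $A\subseteq P$, an \emph{$A$-cut} is a nonempty proper initial segment of $T$ which is invariant under $G_{ZA}$. There are finitely many $A$-cuts, and they divide $T$ into infinite convex sets, the \emph{$A$-intervals}. There is no $\emptyset$-cut.

\emph{Step 1. Every $G_{ZA}$-orbit in $T$ is a dense subset of an $A$-interval.}
An orbit $R$ lies in one $A$-interval $I$. It is cofinal and coinitial in $I$, since otherwise it would define another $A$-cut. Suppose that $R$ misses an open subinterval of $I$. This subinterval contains two points of some orbit $R'$. Having no point of $R$ in between is an invariant equivalence relation on $R'$ which is not equality, so it is total. This is impossible, as $R'$ is cofinal and coinitial in $I$ too.

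\emph{Step 2. Every $A$-cut is an $\{a\}$-cut for some $a\in A$.}
Otherwise there is a cut for which a minimal such set has the form $A=A_0uv$. Write it as $j(u,v)$, and transport this notation to the conjugates of $(u,v)$ over $ZA_0$. By minimality and primitivity, $j(\,\cdot\,,v)$ is injective on $[u/ZA_0v]$, and $j(u,\cdot\,)$ is injective on $[v/ZA_0u]$.

We choose points $u_1,s_1,v_1,t_1,u_2,s_2,\dots$ in this order. Let $u_n\ne u$ be conjugate to $u$ over $ZA_0v$ and all points chosen before, and let $s_n\in T$ lie in exactly one of $j(u,v)$ and $j(u_n,v)$. Let $v_n\ne v$ be conjugate to $v$ over $ZA_0u$ and all points chosen before, and let $t_n\in T$ lie in exactly one of $j(u,v)$ and $j(u,v_n)$. There are $i<n$ such that $(u,u_i)$ and $(u,u_n)$ are copies of each other. By \eqref{eq:binary},
$$(u,u_i,v,v_i)\equiv_{ZA_0}(u,u_n,v,v_i).$$
Each quadruple defines four cuts. For the left one, $s_i$ separates the two cuts with first argument $u$ from the other two. For the right one, $t_i$ separates the two cuts with second argument $v$ from the other two. So a chain of four cuts is split into a lower and an upper half in two different ways, which is absurd.

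\emph{Step 3.} Suppose now that the proposition fails. By Step~1, there is a whole $x$-interval of points $t$ such that $x$ is small over $Zt$. It is neither the first nor the last $x$-interval. Otherwise we could move any finite set of copies of $x$ into $P$ and choose $t$ beyond all of their cuts. As $T$ is one orbit, $Z$ together with a fixed point of $T$ would cover $x$. Thus there are at least two $x$-cuts, and there is a point $t_0$ in the first $x$-interval such that $x$ is big over $Zt_0$.

Moreover, $x$ is small over $Zt$ for every $t$ in the second $x$-interval. Indeed, there is $x'\equiv_Zx$ whose first cut lies above the second cut of $x$. If $x$ were big over $Zt$, then $x\cup x'$ would have a conjugate over $Z$ in which both tuples have $t$ in their second interval.

\emph{Step 4.} Put $P_0=\bigcup_i[x_i/Zt_0]$. Given a colouring, pass to a minimal limit and then to a $Zt_0$-minimal $Zt_0$-limit $\chi$, which is still minimal. Let $S$ be the set of colours of those copies of $x$ which are small over $Zt_0$. By Lemma~\ref{lem:minimal}, $|S|$ is bounded independently of the colouring. Call a set \emph{good} if all copies of $x$ in it have colours in $S$. We show by induction on $|B|$ that every finite $B\subseteq P$ has a good copy. This contradicts $\deg(x)=\infty$.

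We may assume that $B$ contains a copy of $x$. Let $j$ be the least $B$-cut, and let $B'$ consist of those $b\in B$ for which $j$ is not a $\{b\}$-cut. By Step~2, $B'\neq B$, and the first $B'$-interval contains the first two $B$-intervals. By induction $B'$ has a good copy. Since $\chi$ is minimal, there is a finite set each of whose copies contains a good copy of $B'$; otherwise some limit of $\chi$ would have none. As $x$ is big over $Zt_0$, it follows that $B'$ has a good copy $B''\subseteq P_0$.

Choose $t\in T$ with $B't\equiv_ZB''t_0$. The point $t$ lies below all $\{b\}$-cuts for $b\in B'$, so by Step~2 it lies in the first $B'$-interval. By Step~1 we may choose it in the second $B$-interval. A copy of $x$ in $B$ which is not contained in $B'$ has $j$ as its first cut, so it is small over $Zt$ by Step~3. Hence an element of $G_Z$ which sends $B't$ to $B''t_0$ sends $B$ to a good set.
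\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Most of this section is devoted to the following statement.

\begin{prop}
\label{prop:transversal}
In an admissible structure, every transversal tuple has finite degree.
\end{prop}

Suppose that $x$ is a counterexample in $\str M$. Replacing $\str M$ by $\str M(x/\emptyset)$, we may assume that its orbits are $m$ named sorts, one for each entry of $x$. Among such counterexamples in the same language, choose one with minimal age. By Lemma~\ref{lem:profiles}, $x$ is critical. By Proposition~\ref{prop:partite}, it is small over some finite set.

\subsection{Adding a sort of parameters}

We extend $\str M$ by a new sort $C$ containing points over which $x$ is small. These points will stay big as long as $x$ does. The sort $C$ carries an auxiliary linear order $<$, for which we adopt the following convention.
\begin{quote}
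In the extended structure, if two entries $y_i<y_j$ of a tuple $y$ lie in $C$, then $\Prof(y/Z)$ only contains structures in which all points with label $i$ precede all points with label $j$.
\end{quote}
This does not affect tuples with at most one entry in $C$. Subtuples of big tuples are still big, and Lemma~\ref{lem:profiles}(3) holds with the same proof. Bigness over $Z$ depends only on the $G_Z$-orbits of the entries and on their order. If a point $c\in C$ is big over $Z$, then so is every tuple in $[c/Z]$.

\begin{prop}
\label{prop:sort}
There is an admissible structure $\str N$, consisting of $\str M$ and one further orbit $C$ with a linear order $<$, which has the following properties.
\begin{enumerate}
\item[(N1)] Two members of its age can be strongly amalgamated over a common substructure so that the union of their $C$-parts carries any prescribed linear order extending the two given ones.
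\item[(N2)] The tuple $x$ is small over some point of $C$.
\item[(N3)] Let $x'$ be a copy of $x$ which is big over $Z$, and let $y$ be a tuple in $C$ such that $x'$ is small over $Zc$ for each $c\in y$. Then $x'y$ is big over $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $n$. Consider pairs $(Z_0,w)$ in $\str M$, where $w$ is an $n$-tuple, $x$ is big over $Z_0$, and $x$ is small over each $Z_0w_j$. Such pairs exist: add parameters one at a time until $x$ becomes small, and take $n$ conjugates of the last one. Choose a pair with $\Prof(xw/Z_0)$ minimal, and put $\str M_n=\str M(xw/Z_0)$. This admissible structure consists of a copy of $\str M$ and of further sorts $W_1,\dots,W_n$. It has the following property.
\begin{enumerate}
\item[($*$)] Let a copy $x'$ of $x$ be big over $Z$. Let $y$ be a tuple with entries in distinct sorts $W_j$, such that $x'$ is small over $Zc$ for each $c\in y$. Then $x'y$ is big over $Z$.
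\end{enumerate}
To see this, complete $y$ to a tuple $w'$ with one entry in each $W_j$, choosing the missing entries outside $Z$ so that $x'w'_j$ has the type of $xw_j$. Place $Zx'w'$ in $\str M$ according to the labels, with $x'$ going to $x$. Then $(Z_0Z,w')$ is one of the pairs under consideration, so $\Prof(xw'/Z_0Z)=\Prof(xw/Z_0)$ by minimality. This proves ($*$).

Let $B$ be a finite structure with the sorts of $\str M$ and an ordered sort $C$. An increasing injection from its $C$-part to $[n]$ turns $B$ into a structure in the language of $\str M_n$. We call it an \emph{indexing}. By Ramsey's theorem there are sets $J_n\subseteq[n]$, with $|J_n|\to\infty$, such that for $|B|\le k$ membership in $\Age(\str M_n)$ is the same for all indexings in $J_n$. By $k$-boundedness, this then holds for all $B$. Passing to a subsequence of the $n$, we may assume that the answers for $|B|\le k$ do not depend on $n$. Let $\cat N$ be the class of all $B$ whose substructures with at most $k$ points are accepted. If $B$ has an indexing in $J_n$, then $B\in\cat N$ if and only if the indexed structure lies in $\Age(\str M_n)$.

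Property (N1) follows by indexing the union in the prescribed order and amalgamating in $\str M_n$. Let $\str N$ be the Fra\"iss\'e limit of $\cat N$. Its old sorts form a copy of $\str M$, and $C$ is one orbit. The profile of a tuple from the old sorts over a set $Z$ can be computed in $\str M_n$ after indexing $Z$. This gives (N2), and primitivity of the orbits in the old sorts.

For (N3), let $B\in\Prof(x'y/\emptyset)$. Replace each entry of $y$ by as many conjugates over $Zx'$ as $B$ has points with the corresponding label. By (N1) we can arrange them in blocks ordered like $y$. Call the new tuple $y'$, and index $Zx'y'$ in some $J_n$. By ($*$), $x'y'$ is big over $Z$ in $\str M_n$. Give the $C$-points of $B$ the indices of $y'$, in increasing order. The result lies in $\Age(\str M_n)$, hence in the profile of $x'y'$ over $Z$. Forgetting the indices, we obtain $B\in\Prof(x'y/Z)$.

It remains to show that an orbit $R=[c/Z]$ with $c\in C\setminus Z$ is primitive. Let $E$ be an invariant equivalence relation on $R$ other than equality. It is a union of isomorphism types of pairs. Index $Z$ so that three indices are available for $c$. They give three orbits $R_1,R_2,R_3$ over $Z$ in $\str M_n$. The relation $E$ makes sense between points of different $R_i$. It is transitive on each triple from $R_1\times R_2\times R_3$, since such a triple has a copy in $R$. There are $E$-related pairs between any two of the $R_i$, so there are distinct $u,u'\in R_1$ which are $E$-related to the same point of $R_3$. By transitivity they have the same $E$-neighbours in $R_2$. As $R_1$ is primitive, all its points have the same $E$-neighbours in $R_2$. This set of neighbours is invariant and nonempty, so it is $R_2$. Every increasing pair in $R$ has a copy in $R_1\times R_2$, so $E$ is total.
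\end{proof}

From now on we work in $\str N$. Here $x$ still has infinite degree. It is critical, by Lemma~\ref{lem:profiles} and the minimality of $\Age(\str M)$.

\begin{defin}
For a tuple $y$, let $\Sep(y)$ be the set of all $c\in C$ over which $y$ is small. A tuple in $C$ is \emph{inner} if it is contained in $\Sep(x')$ for some copy $x'$ of $x$. The \emph{gaps} of a finite set are the intervals into which it divides $(C,<)$.
\end{defin}

By (N2), every single point of $C$ is inner.

\begin{lem}
\label{lem:rules}
Let $y$ be a copy of $x$ or an inner tuple, and let $y$ be big over $Z$.
\begin{enumerate}
\item[(a)] If $y$ is inner, then $y\subseteq\Sep(x')$ for a copy $x'$ of $x$ which is big over $Z$.
\item[(b)] For $c\in C$, the tuple $y$ is small over $Zc$ if and only if $c\in\Sep(y)$. For every tuple $y'\subseteq\Sep(y)$, the tuple $yy'$ is big over $Z$.
\item[(c)] If $y'\subseteq\Sep(y)$, then $\Sep(y')\subseteq\Sep(y)\cup y$.
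\item[(d)] If some point of $\Sep(y)$ is big over $y$, then all tuples in $C$ are inner.
\item[(e)] If $y$ is inner, then each gap of $y$ contains a point which is big over $y$ and not in $\Sep(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (a) fails. Take finitely many copies $x^i$ of $x$, and choose disjoint copies $y^i\subseteq\Sep(x^i)$ of $y$. By (N1) we can arrange their entries in blocks, one block for each entry of $y$. Their union then lies in $\Prof(y/\emptyset)=\Prof(y/Z)$. So we can move the configuration to achieve $y^i\equiv_Zy$ for all $i$, with all $x^i$ avoiding $Z$. Now every $x^i$ is small over $Z$. Thus $Z$ covers $x$, contrary to Lemma~\ref{lem:cover}.

For a copy of $x$, item (b) follows from (N3) and Lemma~\ref{lem:profiles}(3). For inner $y$, take $x'$ as in (a). If $y$ is small over $Zc$, then by the case just proved $x'$ is small over $Zc$, and $c\in\Sep(x')$. Hence $yc$ is big over $Z$, and Lemma~\ref{lem:profiles}(3) gives $c\in\Sep(y)$. The converse is clear. We have also shown $\Sep(y)\subseteq\Sep(x')$, which gives the second statement.

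If $c\notin\Sep(y)\cup y$, then $y$ is big over $c$, and so is $y'$ by (b). This proves (c). In (d), the orbit of that point over $y$ contains a copy of every tuple in $C$, and it lies in some $\Sep(x')$.

Suppose that (e) fails for some gap. Choose $x^i$ and $y^i$ in blocks as above, and put $Y=\bigcup_iy^i$. Since $Y$ does not cover $x$, some copy $x'$ is big over $Y$. By (N1), there is $c\in\Sep(x')$ which lies in the corresponding gap of every $y^i$. By (b), $c$ is big over $Y$. So $c\in\Sep(y^i)\subseteq\Sep(x^i)$ for all $i$. As $C$ is one orbit, a single point covers $x$, a contradiction.
\end{proof}

Applying (b) one point at a time, we see that if an inner tuple $y$ is small over a finite set $F\subseteq C$, then $F$ meets $\Sep(y)$.

\subsection{Small inner tuples}

\begin{lem}
\label{lem:exists}
There is an inner tuple $y$ with $\Sep(y)\ne\emptyset$.
\end{lem}

\begin{proof}
Otherwise no inner tuple is small over a subset of $C$. We contradict Lemma~\ref{lem:sequence}.

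First assume that no inner tuple is small over any set. By Lemma~\ref{lem:rules}(d), all tuples in $C$ are inner. Given copies $x^1,\dots,x^l$ of $x$ with union $B$, choose $c_1<\dots<c_l$ with $c_i\in\Sep(x^i)$. This tuple is big over $B$. By Ramsey's theorem $C$ contains an increasing indiscernible sequence of length $l$, and bigness gives a copy of it with $i$-th entry in $[c_i/B]$. So $Z=\emptyset$ has the property in Lemma~\ref{lem:sequence}.

In the remaining case there are an inner tuple $y$, a set $Z_0$ and a point $a$, such that $y$ is big over $Z_0$ and small over $Z_0a$. Expand the members of $\Age(\str N)$ by all partitions of their $C$-part into $|y|$ consecutive, possibly empty intervals. By (N1), this gives a $k$-bounded strong amalgamation class whose limit $\str N'$ is an expansion of $\str N$. We may assume that $y$ has one entry in each part. The profiles of $y$ in $\str N'$, taken without the convention on orders, are its profiles in $\str N$. So Lemma~\ref{lem:free} applies to $y$ in $\str N'$.

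Given $x^1,\dots,x^l$, choose $\str N'$-copies $y^i\subseteq\Sep(x^i)$ of $y$, and take $g$ and $a_1,\dots,a_l$ from Lemma~\ref{lem:free}. Keeping the $gy^i$ fixed, we may move all $gx^i$ away from $Z_0a_1\dots a_l$. Since $gy^i$ is small over $Z_0a_i$, so is $gx^i$ by Lemma~\ref{lem:rules}(b). So $Z_0$ has the property in Lemma~\ref{lem:sequence}.
\end{proof}

\begin{lem}
\label{lem:sides}
There is an inner tuple $y$ with a point of $\Sep(y)$ below all its entries, and there is one with such a point above all its entries.
\end{lem}

\begin{proof}
Let $y$ be inner and $c\in\Sep(y)$. We claim that the gap of $y$ containing $c$ contains an inner tuple $y'$ which is small over $y$. If $c$ is small over $y$, take $y'=c$. Otherwise all tuples are inner, and by Lemma~\ref{lem:rules}(e) the gap contains a point $a\notin\Sep(y)$. By (N1) there is a tuple $y'$, ordered like $yc$, whose last entry lies in $[a/y]$ and whose other entries lie in $[c/y]$. If $y'$ were big over $y$, there would be a copy $y^*c^*$ of $yc$ with $y^*\subseteq[c/y]\subseteq\Sep(y)$ and $c^*\in[a/y]$. Lemma~\ref{lem:rules}(c) would give $c^*\in\Sep(y)$, hence $a\in\Sep(y)$. This proves the claim.

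So some entry $c'$ of $y$ lies in $\Sep(y')$, and all of $y'$ is on one side of $c'$. Applying the claim to $y'$ and $c'$ gives an example for the opposite side.
\end{proof}

\begin{lem}
\label{lem:points}
No point of $C$ is small over a subset of $C$, and all tuples in $C$ are inner.
\end{lem}

\begin{proof}
The second statement follows from the first by Lemmas~\ref{lem:exists} and~\ref{lem:rules}(d). For the first, write $a\preceq b$ if $a=b$ or $a\in\Sep(b)$. This is a quasi-order on $C$ by Lemma~\ref{lem:rules}(c). We must show that it is equality, so suppose that it is not.

Any two upper bounds $b,b'$ of a point $a$ are comparable. To see this, we may assume that the three points are distinct and that $b'\not\preceq b$. Then $b$ is big over $b'$, and so is the pair $(b,a)$ by Lemma~\ref{lem:rules}(b). By Lemma~\ref{lem:sides}, choose an inner $y$ and $c\in\Sep(y)$ such that $c$ is on the same side of $y$ as $b$ is of $a$. By bigness we may assume $y\subseteq[a/b']\subseteq\Sep(b')$ and $c\in[b/b']$. Lemma~\ref{lem:rules}(c) gives $c\in\Sep(b')$, and so $b\preceq b'$.

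Having a common upper bound is therefore an equivalence relation, and by primitivity it is total. Fix $z\in C$, and let $R$ be a $G_z$-orbit of points incomparable with $z$. Its points are big over $z$. So any two points of $R$, together with an upper bound, have a copy inside $R$, and by \eqref{eq:binary} they have an upper bound in $R$. Let $u$ be an upper bound of $z$ and of some $a\in R$. For $a'\in R$, choose an upper bound $v\in R$ of $a$ and $a'$. Then $u$ and $v$ are comparable, and $u\preceq v$ is impossible as $z\not\preceq v$. So $u$ is an upper bound of all of $R$.

There are finitely many such orbits, so some $u\succeq z$ bounds all points incomparable with $z$. By Lemma~\ref{lem:rules}(e), there is a point $b$ incomparable with $u$. Either of $b\preceq z$ and $z\preceq b$ would make it comparable with $u$. So $b$ is incomparable with $z$, and $b\preceq u$, a contradiction.
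\end{proof}

\subsection{Finding a linear order}

For $t\in C$ and $a,b>t$, write $a\sim_tb$ if $a=b$ or the pair $(a,b)$ is big over $t$. By Lemma~\ref{lem:points}, this holds whenever $a\equiv_tb$.

\begin{lem}
\label{lem:equivalence}
If all entries $b$ of a tuple $y$ satisfy $b\sim_ta$, then $y$ is big over $t$. In particular, $\sim_t$ is an equivalence relation.
\end{lem}

\begin{proof}
Putting the two tuples of Lemma~\ref{lem:sides} side by side, we get a tuple $y^*$ with points of $\Sep(y^*)$ both below and above all its entries. Since $a$ is big over $t$, we may assume $y^*\subseteq[a/t]$. By Lemma~\ref{lem:rules}(a), $y^*\subseteq\Sep(x')$ for a copy $x'$ of $x$ which is big over $t$. Let $b\ne a$ be an entry of $y$. As $(a,b)$ is big over $t$, the orbit $[b/t]$ meets $\Sep(y^*)\subseteq\Sep(x')$. The orbit $[a/t]$ meets $\Sep(x')$ as well. By (N1), there is thus a tuple in $\Sep(x')$ with the same order as $y$ and with entries in the same $G_t$-orbits. It is big over $t$ by Lemma~\ref{lem:rules}(b), hence so is $y$.
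\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transversal}]
By Lemmas~\ref{lem:sides} and~\ref{lem:equivalence}, there are $c<p<q$ in $C$ with $p\not\sim_cq$. Put $T=[c/pq]$. For $t\in T$ define the disjoint sets
$$U(t)=\{a>q\mid a\sim_tp\},\qquad V(t)=\{a>q\mid a\sim_tq\}.$$
We claim the following for $t<t'$ in $T$.
\begin{enumerate}
\item If $t'\not\sim_tp$, then $U(t)\subseteq U(t')$.
\item If $t'\sim_tp$, then $V(t)\subseteq V(t')$ and $U(t)$ meets $V(t')$.
\end{enumerate}
Let $a\in U(t)\setminus U(t')$. Then $(p,a)$ is big over $t$ and $t'\in\Sep(pa)$. By Lemma~\ref{lem:rules}(b), $(p,a,t')$ is big over $t$, so $t'\sim_tp$. This proves the first item. In the second we have $t'\not\sim_tq$, and the same argument gives the inclusion. Moreover, $(t',p)$ is big over $t$, and $(t',q)$ is a member of its profile. So there is a point $a$ with $a\equiv_tp$ and $a\equiv_{t'}q$. By (N1) we may take $a>q$, and then $a\in U(t)\cap V(t')$.

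Define a tournament on $T$ as follows. For $t<t'$, put $t\lhd t'$ in the first case and $t'\lhd t$ in the second. The first case holds exactly when $U(t)\subseteq U(t')$, so it is transitive. If $t<t'<t''$ and both consecutive pairs are in the second case, then $U(t)$ meets $V(t')\subseteq V(t'')$. So the second case is transitive too. Hence $\lhd$ has no cyclic triangle, and it is a $G_{pq}$-invariant linear order.

By Lemma~\ref{lem:points}, $T$ contains copies of both $(c,q)$ and $(c,p)$. These are increasing pairs in the first and in the second case, respectively. Now let $t\lhd s\lhd t'$ in $T$. Every point of $[t/pqs]$ is $\lhd$-below every point of $[t'/pqs]$. So one of those two pairs lies in $\Prof(tt'/pq)$ but not in $\Prof(tt'/pqs)$. The pair $(t,t')$ is big over $pq$, and Lemma~\ref{lem:rules}(b) gives $s\in\Sep(tt')$.

Fix $t\lhd t'$. By Lemma~\ref{lem:rules}(a) there is a copy $x'$ of $x$, big over $pq$, with $t,t'\in\Sep(x')$. By Lemma~\ref{lem:rules}(c), $x'$ is small over every $s$ with $t\lhd s\lhd t'$. This contradicts Proposition~\ref{prop:order}.
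\end{proof}

\subsection{Arbitrary tuples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $k\geq 3$ such that $\str M$ is $k$-bounded. By Lemma~\ref{lem:wei}, $\str M$ is admissible. Let $x$ be any $m$-tuple. It is transversal in the admissible structure $\str M(x/\emptyset)$, so $d=\deg(x/\emptyset)$ is finite by Proposition~\ref{prop:transversal}. We show $\deg(x)\le\kappa(\Sigma)d$ for $\Sigma=\{0,1\}^m$.

Take a colouring $\chi$ with $r$ colours and a finite substructure $B$, whose points we identify with $[s]$. Let $n$ be given by Lemma~\ref{lem:GR} for $s$ and $2^r$ colours. Label the points of the members of $\Age(\str M)$ by words in $\{0,1\}^n$ in all possible ways. By strong amalgamation this is a Fra\"iss\'e class, and its limit $\str M'$ is an expansion of $\str M$. Replace $\chi$ by a minimal limit with respect to $\str M'$.

The labels of a copy of $x$ form a word $u\in\Sigma^n$. Let $F(u)$ be the set of colours of the copies with word $u$. If the $m$ labels are distinct, then these copies form one $\Aut(\str M')$-orbit of transversal tuples with profile $\Prof(x/\emptyset)$. In this case $|F(u)|\le d$ by Lemma~\ref{lem:minimal}. Take $\rho$ from Lemma~\ref{lem:GR}, label $b\in B$ by the indicator function of $\rho^{-1}(b)$, and embed the result into $\str M'$. These labels are distinct, and every copy of $x$ in $B$ has a word of the form $h\circ\rho$. So at most $\kappa(\Sigma)d$ colours occur.

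Finally, by a theorem of Zucker \cite[Theorem~8.14]{Zucker}, a Fra\"iss\'e structure with finite Ramsey degrees has a precompact Fra\"iss\'e expansion with the Ramsey property and the expansion property.
\end{proof}

\section{Connections to K\H{o}nig's Lemma and Dynamics}
\label{sec:consequences}

Let $\str M$ be as in Theorem~\ref{thm:main}, and let $\str M^*$ be the expansion just obtained. By \cite[Theorem~1.3]{hadek}, its age is unique up to isomorphism of expansions.

\begin{proof}[Proof of Theorem~\ref{thm:konig}]
Let $\pi:\Age(\str M^*)\to\Age(\str M)$ forget the new relations, and let $d_A$ be the number of expansions of $A$. The category $\Age(\str M^*)$ is Ramsey, and it is confluent by the joint embedding property. By Theorem~\ref{thm:hadek}, the diagram $E\mapsto\cat D_{\pi(E)}$ has a compatible selection $(a_E)$. Put
$$\cat D'_A=\{a_E\mid\pi(E)=A\}.$$
An embedding $f:A\to\pi(E)$ lifts to an embedding $E'\to E$ with $\pi(E')=A$, and then $\cat D_f(a_E)=a_{E'}$. So $\cat D'$ is a subdiagram.
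\end{proof}

The conclusion also passes to many structures which do have algebraicity or imaginaries.

\begin{cor}
The universal minimal flow of $\Aut(\str M)$ is metrizable. Every structure which is first-order interpretable in $\str M$ has an expansion whose automorphism group is oligomorphic and extremely amenable.
\end{cor}

\begin{proof}
Metrizability is equivalent to finiteness of the Ramsey degrees \cite[Theorem~8.14]{Zucker}. The group $\Aut(\str M^*)$ is oligomorphic by precompactness, and extremely amenable since its age is Ramsey \cite{KPT,NVT}. It acts continuously and oligomorphically on every structure interpretable in $\str M$. The closure of its image is extremely amenable, and it is the automorphism group of the expansion by all orbits of this action on tuples.
\end{proof}

\begin{rem}
Finite boundedness supplies the minimal profiles used throughout. Primitivity is used in Lemma~\ref{lem:points} and in Steps~1 and~2 of Proposition~\ref{prop:order}, and otherwise it is only passed from one structure to the next. We do not know whether either hypothesis can be removed.
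\end{rem}

\begin{thebibliography}{99}

\bibitem{metric}
A.~Aranda, D.~Bradley-Williams, J.~Hubi\v cka, M.~Karamanlis, M.~Kompatscher, M.~Kone\v cn\'y, M.~Pawliuk, Ramsey expansions of metrically homogeneous graphs, arXiv:1707.02612.

\bibitem{BHK}
M.~Bodirsky, J.~Hubi\v cka, M.~Kone\v cn\'y, A counterexample to the Ramsey expansion conjecture, arXiv:2612.28215.

\bibitem{BPT}
M.~Bodirsky, M.~Pinsker, T.~Tsankov, Decidability of definability, J. Symb. Log. 78 (2013) 1036--1054.

\bibitem{BHJN}
S.~Brenner, J.~Hubi\v cka, C.~Jahel, J.~Ne\v set\v ril, Parity obstructions to precompact Ramsey expansions, arXiv:2611.38698.

\bibitem{EHN}
D.~M. Evans, J.~Hubi\v cka, J.~Ne\v set\v ril, Automorphism groups and Ramsey properties of sparse graphs, Proc. Lond. Math. Soc. 119 (2019) 515--546.

\bibitem{GR}
R.~L. Graham, B.~L. Rothschild, Ramsey's theorem for $n$-parameter sets, Trans. Amer. Math. Soc. 159 (1971) 257--292.

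\bibitem{hadek}
M.~Hadek, K\H{o}nig = Ramsey: a compactness lemma for Ramsey categories, arXiv preprint (August 2025).

\bibitem{HJ}
A.~W. Hales, R.~I. Jewett, Regularity and positional games, Trans. Amer. Math. Soc. 106 (1963) 222--229.

\bibitem{Hubicka}
J.~Hubi\v cka, Big Ramsey degrees using parameter spaces, Adv. Math. 478 (2025).

\bibitem{HK}
J.~Hubi\v cka, M.~Kone\v cn\'y, Twenty years of Ne\v set\v ril's classification programme of Ramsey classes, Comput. Sci. Rev. 59 (2026) 100814.

\bibitem{HN}
J.~Hubi\v cka, J.~Ne\v set\v ril, All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms), Adv. Math. 356 (2019) 106791.

\bibitem{JLNW}
J.~Jasi\'nski, C.~Laflamme, L.~Nguyen Van Th\'e, R.~Woodrow, Ramsey precompact expansions of homogeneous directed graphs, Electron. J. Combin. 21 (2014).

\bibitem{KPT}
A.~S. Kechris, V.~G. Pestov, S.~Todorcevic, Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups, Geom. Funct. Anal. 15 (2005) 106--189.

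\bibitem{Lachlan}
A.~H. Lachlan, Countable homogeneous tournaments, Trans. Amer. Math. Soc. 284 (1984) 431--461.

\bibitem{Macpherson}
D.~Macpherson, A survey of homogeneous structures, Discrete Math. 311 (2011) 1599--1634.

\bibitem{NR77}
J.~Ne\v set\v ril, V.~R\"odl, Partitions of finite relational and set systems, J. Combin. Theory Ser. A 22 (1977) 289--312.

\bibitem{NR89}
J.~Ne\v set\v ril, V.~R\"odl, The partite construction and Ramsey set systems, Discrete Math. 75 (1989) 327--334.

\bibitem{NVT}
L.~Nguyen Van Th\'e, More on the Kechris--Pestov--Todorcevic correspondence: precompact expansions, Fund. Math. 222 (2013) 19--47.

\bibitem{Sauer}
N.~Sauer, Canonical vertex partitions, Combin. Probab. Comput. 12 (2003) 671--704.

\bibitem{Simon}
P.~Simon, NIP $\omega$-categorical structures: the rank 1 case, Proc. Lond. Math. Soc. 125 (2022) 1253--1331.

\bibitem{Zucker}
A.~Zucker, Topological dynamics of automorphism groups, ultrafilter combinatorics, and the Generic Point Problem, Trans. Amer. Math. Soc. 368 (2016) 6715--6740.

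\bibitem{ZuckerBig}
A.~Zucker, On big Ramsey degrees for binary free amalgamation classes, Adv. Math. 408 (2022) 108585.

\end{thebibliography}

\end{document}
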